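\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Minimal submanifolds and the Alekseevskii theorem]{Minimal submanifolds and the limits of the Alekseevskii theorem}
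\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Einstein manifold of negative scalar curvature on which a connected group of isometries acts cocompactly is the product of a solvmanifold and a compact manifold. We show that just outside this setting there is a whole theory of non-rigid examples: every complete non-degenerate minimal submanifold of $\SL_d(\RR)/\SO(d)$ with bounded second fundamental form, of any dimension and codimension, is the orbit space of a complete Einstein manifold. The method has two applications. Every homogeneous space with compact isotropy of a linear, semisimple or simply-connected Lie group is, after multiplication by a Euclidean space, an orbit in a complete Einstein manifold of cohomogeneity one without singular orbits. In dimension $12$ there are simply-connected, non-contractible Einstein manifolds with cocompact isometry group which are arbitrarily close to a homogeneous one near every point.
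\end{abstract}

\maketitle

\section{Introduction}

An Einstein metric is a Riemannian metric $g$ with $\Ric(g)=c\,g$ for a constant $c$. If $c<0$, then by Bochner's theorem a closed Einstein manifold has no non-zero Killing fields. In the non-compact case symmetries do exist, and one would like to know what they force.

For transitive actions the answer is Alekseevskii's conjecture \cite[7.57]{Bss}: a connected homogeneous Einstein manifold with $c<0$ is diffeomorphic to $\RR^n$. Arroyo and Lafuente \cite{AL} verified it in low dimensions, with a few exceptions such as left-invariant metrics on $\SL_2(\CC)$. B\"ohm and Lafuente \cite{BL} proved it in general. Two extensions were obtained very recently. Chen, Chen and Zhu \cite{CCZ} proved the version for immortal homogeneous Ricci flows. Martinez Wagner \cite{MW} proved that if a \emph{connected} Lie group acts properly and isometrically with \emph{compact} orbit space on an Einstein manifold with $c<0$, then the orbits are Einstein solvmanifolds and split off as a Riemannian factor.

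This article is about the first cases not covered by these theorems. An action of cohomogeneity one with a singular orbit can have non-contractible orbits, as rotations of hyperbolic space already show (see \cite{Bhm} for many more examples). Orbit space $S^1$ is excluded by \cite{MW}. For orbit space $\RR$, all the examples we are aware of, such as warped products and those in \cite{Th}, are covered by a Euclidean space.

\begin{question}
Let $M$ be a complete, simply-connected Einstein manifold with $c<0$. Is $M$ diffeomorphic to $\RR^n$ if it is foliated by homogeneous hypersurfaces? Is it so if its isometry group is cocompact and its geometry is almost homogeneous near each point?
\end{question}

Both answers are negative, and the counterexamples come from a general construction. Let $P_d=\SL_d(\RR)/\SO(d)$, and let $X\subset P_d$ be a complete totally geodesic submanifold. Up to scaling, this includes Euclidean spaces and all symmetric spaces of non-compact type with their Killing metric. We call a minimal immersion into $X$ \emph{non-degenerate} if its Jacobi operator is an isomorphism $C^{2,1/2}\to C^{0,1/2}$ between spaces of bounded H\"older sections of the normal bundle. Our first result is the following.

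\begin{teointro}\label{mainA}
Let $f:\Sigma\to X$ be a complete, non-degenerate minimal immersion with bounded second fundamental form. For every sufficiently large multiple $m$ of $d$, the manifold $\Sigma\times\RR^{m+1}$ carries a complete Einstein metric of negative scalar curvature and bounded curvature, invariant under a free and proper action of $\RR\ltimes\RR^m$ with orbit space $\Sigma$. As $m\to\infty$, the quotient metrics converge uniformly to a fixed multiple of the metric induced by $f$. Moreover, $\Sigma\times\RR^m$ carries a complete expanding Ricci soliton.
\end{teointro}

The construction is equivariant, and then non-degeneracy is only needed for invariant sections. For a cocompact group this just means that there are no invariant Jacobi fields. It is also enough that $f$ be almost minimal (Theorem \ref{analytic}). This leads to our second result: in cohomogeneity one, the Einstein condition puts no restriction on the homotopy type of the orbits, even if all of them are principal.

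\begin{teointro}\label{mainB}
Let $G$ be a Lie group admitting a finite-dimensional representation with discrete kernel, and let $K$ be a compact subgroup with $G/K$ connected and of positive dimension. For infinitely many $m$, the manifold $G/K\times\RR^{m+2}$ carries a complete Einstein metric of negative scalar curvature and bounded curvature on which a group $\widehat G=(G\times\RR)\ltimes\RR^m$ acts properly and isometrically. All orbits are hypersurfaces of type $\widehat G/K$, and the orbit space is $\RR$. Towards both ends of the orbit space the metric converges to an Einstein solvmanifold.
\end{teointro}

The hypothesis holds for all compact, linear and semisimple groups. By Ado's theorem it also holds for all simply-connected groups.

\begin{corollary}
For every simply-connected Lie group $G$, for instance $\SL_2(\CC)$, some product $G\times\RR^N$ carries a complete Einstein metric of negative scalar curvature with a free isometric action of cohomogeneity one.
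\end{corollary}

Our third result shows that the Alekseevskii theorem is unstable in a fixed dimension, and that the connectedness assumption in \cite{MW} cannot be replaced by almost homogeneity.

\begin{teointro}\label{mainC}
There are complete, simply-connected, non-contractible Einstein manifolds $(M_j^{12},g_j)$ with $\Ric(g_j)=-7g_j$ and cocompact isometry groups such that, for every choice of points $p_j\in M_j$, a subsequence of $(M_j,g_j,p_j)$ converges smoothly to a simply-connected Einstein solvmanifold. No $M_j$ is the Riemannian product of a homogeneous manifold and a compact one.
\end{teointro}

Let us comment on earlier work. The metrics come from solutions of the \emph{harmonic-Einstein equations}, which Lott \cite{Lt1,Lt2} found in the study of collapsing Ricci flows. The closest work to ours is that of Lafuente and Thompson \cite{LT}. They relate solutions on closed surfaces to Higgs bundles and branched minimal surfaces, and they extend the resulting solitons to Einstein metrics in one more dimension. For holomorphic maps the equations become twisted K\"ahler--Einstein equations (cf.\ \cite{ST}). In both cases there is a reduction to a scalar equation, which has no analogue for a general submanifold. The metrics in Theorem \ref{mainC} are of the holomorphic kind, so the point there is their geometry rather than their existence.

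The idea of the proof is that repeating the fibre $\RR^d$ many times makes the coupling constant $\lambda$ of the harmonic-Einstein equations large, and that at $\lambda=\infty$ these equations describe isometric harmonic maps, that is, minimal immersions. The limit is singular, since the Ricci tensor drops out. We solve for the map at unit scale and for the metric at scale $\lambda^{-1/2}$. Large coupling constants were used for the associated flow by M\"uller \cite{Mul}, and the local inversion of $g\mapsto\Ric(g)+\lambda g$ was studied by Delay \cite{Del}. We fix the gauge by DeTurck's method \cite{DT}.

These are existence results, and we do not classify Einstein manifolds with non-compact orbit space. We do not estimate the dimension $m$ in Theorem \ref{mainB}, and we make no claim about degenerate minimal submanifolds.

The article has four more sections. Section \ref{structure} contains the reduction of the Einstein equation and a maximum principle. Theorems \ref{mainA}, \ref{mainB} and \ref{mainC} are proved in Sections \ref{large}, \ref{noncompact} and \ref{disconnected}, respectively.

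\section{Structure of the Einstein metrics}\label{structure}

We view $P_d$ as the space of inner products $h$ of determinant one on $\RR^d$, with metric $\frac18\tr\big((h^{-1}dh)^2\big)$ and with the isometric action $a\cdot h=h(a^{-1}\cdot,a^{-1}\cdot)$ of $\SL_d(\RR)$. It has non-positive sectional curvature. We write $g_X$ for the induced metric on $X$. For a metric $g$ on $\Sigma$, a map $\Phi:\Sigma\to X$ and $\lambda>0$, the harmonic-Einstein equations are
\begin{equation}\label{HE}
\Ric(g)=\lambda\,(\Phi^*g_X-g),\qquad \Phi:(\Sigma,g)\to X\ \text{ is harmonic}.
\end{equation}
The next statement is essentially contained in \cite{Lt1,LT}. We include the computation in order to keep track of $\lambda$.

\begin{proposition}\label{reduction}
Let $(g,\Phi)$ solve \eqref{HE} with $\lambda=2k$, $k\in\mathbb N$, and with $g$ complete. Put $m=kd$, and let $h_x$ be the sum of $k$ copies of $\Phi(x)$, an inner product on $\RR^m$. Then
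\begin{equation}\label{metric}
\bar g=\tfrac2d\,g+dt^2+e^{2t}h_x(dz,dz),\qquad (x,t,z)\in\Sigma\times\RR\times\RR^m,
\end{equation}
has the following properties.
\begin{itemize}
\item[(i)] It is complete and $\Ric(\bar g)=-m\bar g$. Its curvature is bounded if $d\Phi$, $\nabla d\Phi$ and the curvature of $g$ are bounded.
\item[(ii)] It is invariant under the group $\RR\ltimes\RR^m$ generated by translations in $z$ and the maps $(t,z)\mapsto(t+s,e^{-s}z)$.
\item[(iii)] If $\Gamma$ acts isometrically on $(\Sigma,g)$ and $\Phi$ is equivariant for $\pi:\Gamma\to\SL_d(\RR)$, then $\bar g$ is invariant under $(x,t,z)\mapsto(ax,t,\pi(a)^{\oplus k}z)$, $a\in\Gamma$.
\item[(iv)] The hypersurface $t=0$ is a complete expanding Ricci soliton.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a metric $g_Y+\mathcal G_y(dz,dz)$ on $Y\times\RR^m$, and put $\ell=\frac12\log\det\mathcal G$. The mixed part of its Ricci tensor vanishes, and the vertical and horizontal parts are (see \cite[\S4]{Lt2})
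\begin{gather*}
-\tfrac12\Big(\Delta\mathcal G-\sum_i\nabla_i\mathcal G\,\mathcal G^{-1}\nabla_i\mathcal G+\la\nabla\ell,\nabla\mathcal G\ra\Big),\\
\Ric(g_Y)-\Hess\ell-\tfrac14\tr(\mathcal G^{-1}d\mathcal G\,\mathcal G^{-1}d\mathcal G).
\end{gather*}
Take $Y=\Sigma\times\RR$ and $\mathcal G=e^{2t}h$, so that $\ell=mt$. As $X$ is totally geodesic, $\Phi$ is harmonic into $P_d$, which means that $\Delta h=\sum_i\nabla_ih\,h^{-1}\nabla_ih$. So the vertical part is $-m\mathcal G$. Since $\tr(h^{-1}dh)=0$, the horizontal part is
\[
\Ric(g)-2k\,\Phi^*g_X-m\,dt^2=-m\big(\tfrac2d\,g+dt^2\big).
\]
The metric is complete because $Y$ is complete and $\RR^m$ acts isometrically and transitively on the fibres. In an adapted orthonormal frame, its curvature is a polynomial in $d\Phi$, $\nabla d\Phi$ and the curvature of $g$. This proves (i), and (ii) and (iii) are immediate.

For the metric $g'$ of the hypersurface $t=0$, the same formulas give $\Ric(g')+mg'=m\,h(dz,dz)=\frac m2\mathcal L_Zg'$, where $Z$ is the Euler field of $\RR^m$. This is (iv).
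\end{proof}

We will use the following standard form of the maximum principle three times. On sections of a Euclidean vector bundle with a metric connection we write $\Delta=-\nabla^*\nabla$.

\begin{lemma}\label{maxprinciple}
Let $\Sigma$ be complete, with Ricci curvature bounded below. Let $B$ be a smooth symmetric endomorphism of such a bundle, with $B\le\mu$ for a function $\mu$. Suppose that $\varphi>0$ is smooth, that $|\nabla\log\varphi|$ is bounded, and that $(\Delta+\mu)\varphi\le-c\varphi$ for a constant $c>0$. Then for every locally H\"older section $\psi$ with $\psi/\varphi$ bounded, there is a unique $C^2$ section $s$ with $s/\varphi$ bounded and $(\Delta+B)s=\psi$. It satisfies $c\,\sup|s/\varphi|\le\sup|\psi/\varphi|$.
\end{lemma}

\begin{proof}
Let $s$ be a solution and $q=|s|/\varphi$. Where $s\ne0$, Kato's inequality gives $\Delta|s|\ge-\mu|s|-|\psi|$, and so
\[
\Delta q+2\la\nabla\log\varphi,\nabla q\ra\ge cq-|\psi|/\varphi .
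\]
The Omori--Yau principle \cite{Yau}, applied to $q^2$, gives the estimate and hence uniqueness. By the usual maximum principle, the same estimate holds on compact domains for zero boundary values. These Dirichlet problems are therefore solvable, and an exhaustion together with interior Schauder estimates gives existence.
\end{proof}

\section{Large coupling constant}\label{large}

In this section we solve \eqref{HE} near an almost minimal immersion $f:\Sigma^n\to X$. We denote by $g_0$ the induced metric, by $\II$ the second fundamental form, and by $H=\tr_{g_0}\II$ the mean curvature vector. The Jacobi operator on the normal bundle is
\[
J=\Delta^\perp+B,\qquad B\nu=\sum_i\big(R^X(\nu,e_i)e_i\big)^\perp+\sum_{i,j}\la\II_{ij},\nu\ra\II_{ij}.
\]
Whether or not $f$ is minimal, $J\nu$ is the normal part of the first variation of $H$ in the normal direction $\nu$.

We write $\|s\|_l$ for the $C^{l,1/2}$ norm with respect to $g_0$. For a smooth weight $w:\Sigma\to(0,1]$ we put $\|s\|_{l,w}=\|s/w\|_l$. We also fix a group $\Gamma$, possibly trivial, which acts on $\Sigma$ and isometrically on $X$, so that $f$ is equivariant and $w$ is invariant. All sections below are $\Gamma$-invariant.

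\begin{theorem}\label{analytic}
Assume that $g_0$ is complete and that, for some constants $\Lambda,\Lambda_0,\Lambda_1,\dots$,
\begin{itemize}
\item[(a)] $|\nabla^l\II|\le\Lambda_l\,w$ and $|\nabla^{l+1}\log w|\le\Lambda_l$ for all $l\ge0$;
\item[(b)] $J$ has an inverse satisfying $\|J^{-1}\psi\|_{2,w}\le\Lambda\|\psi\|_{0,w}$.
\end{itemize}
There are $\delta,\lambda_0,C>0$, depending only on $n$, $X$ and these constants, with the following property. If $\|H\|_{1,w}\le\delta$ and $\lambda\ge\lambda_0$, then \eqref{HE} has a smooth equivariant solution
\[
\Phi=\exp_f\nu,\qquad g=\Phi^*g_X+u,
\]
where $\nu$ is normal, $g$ is complete, and
\begin{equation}\label{bounds}
\|\nu\|_{3,w}\le C\big(\|H\|_{1,w}+\lambda^{-1/4}\big),\qquad \lambda|u|+\lambda^{1/2}|\nabla u|+|\nabla^2u|\le C.
\end{equation}
\end{theorem}

The proof takes up the next four subsections. All constants depend only on the data in the statement, and not on $\lambda$.

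By (a), the curvatures of $g_0$ and of the normal bundle are bounded with all their derivatives. Along a unit speed geodesic $c$ of $\Sigma$, the function $\frac12d_X(f(c(0)),f(c(s)))^2$ has second derivative at least $1-\Lambda_0s$. So there are no short geodesic loops, and the injectivity radius is bounded below. Schauder estimates therefore hold with uniform constants. In particular, (b) gives $\|J^{-1}\psi\|_{3,w}\le C\|\psi\|_{1,w}$. Note also that $\|s\|_l\le C\|s\|_{l,w}$ for $l\le 3$.

\subsection{The gauge}

For $\nu$ small in $C^1$, the map $\Phi=\exp_f\nu$ is an immersion. Let $\gamma=\gamma_\nu$ be its induced metric and $\II_\nu$ its second fundamental form. For $g=\gamma+u$, consider the DeTurck field $W=\tr_g(\nabla^g-\nabla^\gamma)$. The identity map $(\Sigma,g)\to(\Sigma,\gamma)$ has tension field $-W$, so the tension field of $\Phi:(\Sigma,g)\to X$ is
\begin{equation}\label{tension}
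\tr_g\II_\nu-d\Phi(W).
\end{equation}
Let $\Pi_\nu$ be parallel transport from $\Phi(x)$ to $f(x)$, followed by projection onto the normal space of $f$. For small $\nu$ it is injective on the normal space of $\Phi$. We will solve
\begin{align}
\Pi_\nu(\tr_g\II_\nu)&=0,\label{E1}\\
\Ric(g)-\tfrac12\mathcal L_Wg+\lambda u&=0,\label{E2}
\end{align}
and then show that $W=0$. By \eqref{tension} this gives \eqref{HE}.

\subsection{The two scales}

Put $\varepsilon=\lambda^{-1/2}\le1$ and $u=\varepsilon^2v$. We measure $v$ in the norms
\[
\sn{v}_l=\sum_{i\le l}\varepsilon^i\sup|\nabla^iv|+\varepsilon^{l+1/2}[\nabla^lv]_{1/2}.
\]
These are the $C^{l,1/2}$ norms at scale $\varepsilon$. Products and compositions with smooth functions thus satisfy the usual estimates, uniformly in $\varepsilon$. Moreover,
\begin{equation}\label{compare}
\sn{s}_0\le\|s\|_0,\qquad \|u\|_1\le C\varepsilon^{1/2}\sn{v}_2 .
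\end{equation}
Let $L_\varepsilon=1-\frac12\varepsilon^2\Delta$, acting on symmetric $2$-tensors. Lemma \ref{maxprinciple} with $\varphi=1$ shows that $L_\varepsilon$ is invertible, with $\sup|v|\le\sup|L_\varepsilon v|$. Schauder estimates on balls of radius comparable to $\varepsilon$ then give
\begin{equation}\label{resolvent}
\sn{v}_2\le C\sn{L_\varepsilon v}_0 .
\end{equation}

Write $j^l\nu=(\nu,\nabla\nu,\dots,\nabla^l\nu)$. The left-hand side of \eqref{E1} is a smooth function of $x$, $j^2\nu$ and $u$. By Taylor's formula it equals $H+J\nu+Q_1$, where
\begin{equation}\label{Q1}
Q_1=(\tr_{g_0+u}-\tr_{g_0})\II+A_0(x,j^2\nu,u)\cdot j^2\nu,\qquad A_0(x,0,0)=0.
\end{equation}

For \eqref{E2} we use the Ricci--DeTurck formula \cite[Lemma 2.1]{Shi}:
\[
\Ric(g)-\tfrac12\mathcal L_Wg=\Ric(\gamma)-\tfrac12g^{ab}\nabla^\gamma_a\nabla^\gamma_bu+\operatorname{Rm}(\gamma)*u+\nabla^\gamma u*\nabla^\gamma u,
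\]
where $*$ denotes bilinear expressions whose coefficients are smooth functions of $\gamma$ and $u$. The metric $\gamma$ is a function of $x$ and $j^1\nu$. Replacing $\nabla^\gamma$ by the connection $\nabla$ of $g_0$ only produces terms with at most one derivative on each factor $u$, whose coefficients depend on $j^3\nu$. Hence the left-hand side of \eqref{E2} equals $L_\varepsilon v+\Ric(\gamma_\nu)+Q_2$, where
\begin{equation}\label{Q2}
Q_2=-\tfrac12(g^{ab}-g_0^{ab})\,\varepsilon^2\nabla_a\nabla_bv+\varepsilon\,A_1(x,j^3\nu,v,\varepsilon\nabla v,\varepsilon).
\end{equation}
The maps $A_0$ and $A_1$ are smooth. By (a), they and their derivatives are bounded uniformly in $x$, as long as the arguments stay bounded and $j^1\nu$ and $u$ stay small.

\subsection{The fixed point}

Consider the map
\[
T(\nu,v)=\big(-J^{-1}(H+Q_1),\ -L_\varepsilon^{-1}(\Ric(\gamma_\nu)+Q_2)\big)
\]
on the set $\mathcal B=\{\|\nu\|_{3,w}\le r,\ \sn{v}_2\le R\}$. For small $r$, the map $\nu\mapsto\Ric(\gamma_\nu)$ is bounded and Lipschitz from $\|\cdot\|_{3,w}$ to $\|\cdot\|_0$. By \eqref{compare} and \eqref{resolvent}, we can fix $R$, independent of $\varepsilon$ and of small $r$, such that $\sn{L_\varepsilon^{-1}\Ric(\gamma_\nu)}_2\le R/2$.

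Each term of \eqref{Q1} contains a factor $\II$ or $j^2\nu$, and this factor absorbs the weight. Thus \eqref{compare}--\eqref{Q2} give a constant $C_1\ge1$ such that, for small $r$ and $\varepsilon$, the components of $T$ satisfy on $\mathcal B$
\begin{equation}\label{selfmap}
\begin{aligned}
\|T_1\|_{3,w}&\le C_1\big(\|H\|_{1,w}+r\|\nu\|_{3,w}+\varepsilon^{1/2}\big),\\
\sn{T_2}_2&\le R/2+C_1(r+\varepsilon).
\end{aligned}
\end{equation}
In the same way, the values at two points of $\mathcal B$ satisfy
\begin{equation}\label{lipschitz}
\begin{aligned}
\|T_1-T_1'\|_{3,w}&\le C_1(r+\varepsilon^{1/2})\|\nu-\nu'\|_{3,w}+C_1\varepsilon^{1/2}\sn{v-v'}_2,\\
\sn{T_2-T_2'}_2&\le C_1\|\nu-\nu'\|_{3,w}+C_1(r+\varepsilon)\sn{v-v'}_2 .
\end{aligned}
\end{equation}
Fix a small $r\le1/(8C_1)$, and then take $\delta$ and $\varepsilon$ small. By \eqref{selfmap}, $T$ maps $\mathcal B$ into itself. By \eqref{lipschitz}, it is a contraction for the norm $4C_1\|\nu\|_{3,w}+\sn{v}_2$. Its fixed point solves \eqref{E1} and \eqref{E2}, and it satisfies \eqref{bounds} by \eqref{selfmap}. The metric $g$ is uniformly equivalent to $g_0$, hence complete. By \eqref{bounds}, its curvature is bounded independently of $\lambda$.

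\subsection{Regularity and removal of the gauge}

Suppose that $\nu\in C^{l+1,1/2}_{\rm loc}$ and $u\in C^{l,1/2}_{\rm loc}$, as is the case for $l=2$. Equation \eqref{E1} is a quasilinear system for $\nu$ whose principal part is close to that of $\Delta^\perp$, and whose coefficients depend on $j^1\nu$ and $u$. Hence $\nu\in C^{l+2,1/2}_{\rm loc}$. Now \eqref{E2} expresses $g^{ab}\nabla_a\nabla_bu$ as a smooth function of $j^3\nu$, $u$ and $\nabla u$, so $u\in C^{l+1,1/2}_{\rm loc}$. By induction the solution is smooth.

Apply the Bianchi operator $\beta=\operatorname{div}_g-\frac12d\tr_g$ to \eqref{E2}. It annihilates $g$ and $\Ric(g)$, and
\[
\beta(\gamma)=-\gamma(W,\cdot),\qquad \beta(\mathcal L_Wg)=g(\Delta_gW,\cdot)+\Ric(g)(W,\cdot).
\]
Since $u=g-\gamma$, we obtain
\[
\Delta_gW+\big(\Ric(g)-2\lambda\gamma\big)W=0,
\]
where the $2$-tensors are regarded as endomorphisms by means of $g$. For large $\lambda$ the endomorphism in brackets is at most $-1$. The field $W$ is bounded by \eqref{bounds}, so Lemma \ref{maxprinciple} gives $W=0$. This proves Theorem \ref{analytic}. \qed

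\begin{proof}[Proof of Theorem \ref{mainA}]
A minimal immersion with bounded $\II$ is a graph over balls of a uniform size. By elliptic regularity, all derivatives of $\II$ are bounded. Apply Theorem \ref{analytic} with $w=1$ and $\lambda=2k$, and then Proposition \ref{reduction}. By \eqref{bounds}, the quotient metrics $\frac2d\,g$ converge to $\frac2d\,g_0$.
\end{proof}

\begin{remark}
Minimality cannot be avoided. If $(g_j,\Phi_j)$ solves \eqref{HE} with $\lambda_j\to\infty$ and with uniformly bounded Ricci curvature, then $\Phi_j^*g_X-g_j\to0$. So any $C^1$ limit is an isometric harmonic map, that is, a minimal immersion.
\end{remark}

\section{Non-compact orbit space}\label{noncompact}

We now prove Theorem \ref{mainB}. Let $n=\dim G/K+1\ge2$, and fix a complement $\mathfrak m$ of $\mathfrak k$ in $\mathfrak g$. We will construct a $G$-equivariant immersion of $\Sigma=G/K\times\RR$ into some $P_d$ which is everywhere close to one explicit minimal hypersurface of $\HH^{n+1}$.

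\subsection{The model hypersurface}\label{model}

Write $\HH^{n+1}=\{(\zeta,s,y)\in\RR^{n-1}\times\RR\times\RR_{>0}\}$, with metric $y^{-2}(|d\zeta|^2+ds^2+dy^2)$. For $\rho\in\RR$ put
\[
\sigma=\frac1{\cosh n\rho},\qquad\tau=\tanh n\rho,\qquad y(\rho)=\sigma^{1/n},\qquad s(\rho)=\int_0^\rho y^{n+1}.
\]
The hypersurface $(\zeta,\rho)\mapsto(\zeta,s(\rho),y(\rho))$ is the parabolic catenoid of \cite{dCD}. Since $y'=-\tau y$ and $s'=\sigma y$, its metric is $d\rho^2+y^{-2}|d\zeta|^2$. For the unit normal $y(\tau\partial_s+\sigma\partial_y)$, the principal curvatures are $\sigma$, with multiplicity $n-1$, and $-(n-1)\sigma$. So it is minimal, and $|\II|^2=n(n-1)\sigma^2$.

Suppose that $\HH^{n+1}$ is totally geodesic in $P_d$, and regard the catenoid as a submanifold of $P_d$. On the normal line inside $\HH^{n+1}$, the endomorphism $B$ is multiplication by $n(n-1)\sigma^2-n$. On the orthogonal complement $B\le0$, because $P_d$ is non-positively curved. As $\sigma\le1$,
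\begin{equation}\label{potential}
B\le\mu_0:=n(n-2)\sigma^2 .
\end{equation}
On functions of $\rho$ we have $\Delta=\partial_\rho^2+(n-1)\tau\partial_\rho$. Hence, for $p\in\RR$,
\[
\Delta y^p=-\big(p(n-1-p)\tau^2+np\,\sigma^2\big)y^p .
\]
Using $\sigma^2+\tau^2=1$ and $\sigma^2=y^{2n}\le y^{n-3/2}$, we get
\[
(\Delta+\mu_0)y^{n-3/2}\le-\tfrac14y^{n-3/2},\qquad(\Delta+\mu_0)y^{1/2}\le-\tfrac14y^{1/2}+n^2y^{n-3/2}.
\]
Therefore the functions $w=y^{1/2}$ and $\varphi=y^{1/2}+4n^2y^{n-3/2}$ satisfy
\begin{equation}\label{barrier}
w\le\varphi\le(1+4n^2)w,\qquad(\Delta+\mu_0)\varphi\le-\tfrac14w .
\end{equation}

\subsection{A spacelike orbit}

We want to replace the factor $\RR^{n-1}$ by a large copy of $G/K$. In general $G$ has no useful isometric action on a Euclidean space, but an indefinite space will do.

\begin{lemma}\label{spacelike}
There are a representation $G\to\SL(V)$ preserving a non-degenerate symmetric bilinear form $\la\cdot,\cdot\ra$, a $K$-fixed vector $x_0\in V$, and a $K$-invariant orthogonal decomposition $V=V_+\oplus V_-$ into a positive and a negative definite subspace, such that $\xi\mapsto\xi x_0$ maps $\mathfrak m$ injectively into $V_+$.
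\end{lemma}

\begin{proof}
Let $\pi_0$ be a matrix representation of $G$ with discrete kernel. We may assume that $\pi_0(K)$ consists of orthogonal matrices. The squared Euclidean distance to $\pi_0(K)$ is $K$-bi-invariant and smooth near $\pi_0(K)$. For $0\ne\xi\in\mathfrak m$, its second derivative along $\pi_0(\exp t\xi)$ at $t=0$ is positive. Approximate it in $C^2$ near $\pi_0(K)$ by a polynomial, and average over $K\times K$. This gives a $K$-bi-invariant function $F$ on $G$, polynomial in $\pi_0$, with
\[
\tfrac{d^2}{dt^2}\big|_{0}F(\exp t\xi)>0\qquad\text{for }0\ne\xi\in\mathfrak m .
\]

The right translates of $F$ span a finite-dimensional representation $U$, which consists of left $K$-invariant functions. So both $F\in U$ and evaluation at the identity, $\mathrm{ev}\in U^*$, are fixed by $K$. Let $V=U\oplus U^*$, with quadratic form $(u,\alpha)\mapsto2\alpha(u)$, and let $x_0=(F,-\mathrm{ev})$. Then
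\[
\la\xi x_0,\xi x_0\ra=2\,\mathrm{ev}(\xi^2F)>0\qquad\text{for }0\ne\xi\in\mathfrak m .
\]
Thus $\mathfrak mx_0=\mathfrak gx_0$ is positive definite and $K$-invariant. As $K$ is compact, its orthogonal complement splits $K$-invariantly into a positive and a negative definite part. We add the positive part to $\mathfrak mx_0$ to obtain $V_+$.
\end{proof}

\subsection{The immersion}

Let $V'=V\oplus\RR e_0$, where $e_0\perp V$ and $\la e_0,e_0\ra=1$, and let $\RR^d=V'\oplus\RR e_+\oplus\RR e_-$. Extend the action of $G$ trivially to a representation $\pi:G\to\SL_d(\RR)$. Let $o\in P_d$ be the inner product which is $\pm\la\cdot,\cdot\ra$ on $V_\pm$, for which $V_+\perp V_-$, and for which $e_0,e_+,e_-$ are orthonormal and orthogonal to $V$. It is fixed by $K$.

For $a\in V'$ define endomorphisms $E_a$ and $D$ of $\RR^d$ by
\begin{gather*}
E_ae_-=\sqrt2\,a,\qquad E_ab=-\sqrt2\la a,b\ra e_+\quad(b\in V'),\qquad E_ae_+=0,\\
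De_\pm=\pm e_\pm,\qquad D|_{V'}=0 .
\end{gather*}
They satisfy $[E_a,E_b]=0$ and $[D,E_a]=E_a$. For $\xi\in\mathfrak g$, acting through $\pi$, we have $[\xi,E_a]=E_{\xi a}$ and $[\xi,D]=0$. We write $y^D=\exp((\log y)D)$.

Let $S=\mathfrak mx_0\oplus\RR e_0$, a Euclidean space of dimension $n$. The elements $D$ and $E_a$, $a\in S$, span an Iwasawa subalgebra of a copy of $\mathfrak{so}(n+1,1)$. This copy acts on $S\oplus\RR e_+\oplus\RR e_-$ and is closed under transposition. At $o$, the Killing fields $D$ and $E_a$ are orthogonal, of lengths $1$ and $|a|$. Hence
\begin{equation}\label{hyperbolic}
(a,y)\longmapsto\exp(E_a)\,y^D\cdot o,\qquad a\in S,\ y>0,
\end{equation}
is an isometric, totally geodesic embedding of $\HH^{n+1}$ in $P_d$.

For $L>0$ define the $G$-equivariant map $f_L:\Sigma\to P_d$ by
\[
f_L(aK,\rho)=\pi(a)\exp\big(LE_{x_0}+s(\rho)E_{e_0}\big)\,y(\rho)^D\cdot o,\qquad a\in G.
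\]
It is well defined because $K$ fixes $x_0$, $e_0$ and $o$, and commutes with $D$.

\begin{lemma}\label{approx}
For all large $L$, the map $f_L$ is a complete immersion. With $w=y(\rho)^{1/2}$ it satisfies hypotheses (a) and (b) of Theorem \ref{analytic}, with constants independent of $L$, and $\|H\|_{1,w}\le C/L$.
\end{lemma}

\begin{proof}
By equivariance it suffices to work near a point $(eK,\rho_0)$. We denote the values of $y,s,\sigma,\tau$ at $\rho_0$ by a subscript $0$. Put
\[
\eta=y_0/L,\qquad b=\exp(LE_{x_0}+s_0E_{e_0})\,y_0^D .
\]
The bracket relations give $\Ad(b^{-1})(\eta\xi)=\eta\xi+E_{\xi x_0}$. So in the coordinates $(\xi,r)\mapsto(\exp(\eta\xi)K,\rho_0+r)$, $\xi\in\mathfrak m$, we have
\begin{equation}\label{chart}
b^{-1}f_L(\xi,r)=\exp(\eta\xi+E_{\xi x_0})\exp\big(\tilde s(r)E_{e_0}\big)\,\tilde y(r)^D\cdot o,
\end{equation}
where
\[
\tilde y=\frac{y}{y_0}=(\cosh nr+\tau_0\sinh nr)^{-1/n},\qquad\tilde s=\frac{s-s_0}{y_0}=\sigma_0\int_0^r\tilde y^{\,n+1}.
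\]

Restrict to $|\xi|,|r|\le1$. The right-hand side of \eqref{chart} depends smoothly on $\eta\in[0,1]$ and on $(\sigma_0,\tau_0)$ in the \emph{closed} half circle $\sigma_0^2+\tau_0^2=1$, $\sigma_0\ge0$. For $\eta=0$ and $\sigma_0>0$ it is congruent to a piece of the catenoid in the hyperbolic space \eqref{hyperbolic}. For $\eta=\sigma_0=0$ it is a piece of a totally geodesic $\HH^n$. By compactness of the parameter set, the following statements hold uniformly in $\rho_0$ once $L$ is large.
\begin{itemize}
\item The map $f_L$ is an immersion. In these coordinates its metric differs from that of the catenoid by $O(\eta)$ in each $C^l$ norm. In particular $|d\rho|\le2$, and so the $G$-invariant metric $g_0$ is complete.
\item We have $|\nabla^lH|\le C_l\,\eta$ and $|\nabla^l\II|\le C_l(\eta+\sigma_0)$, and all derivatives of $\log w$ are bounded. Since $\eta=y_0/L$ and $\sigma_0=y_0^n$, this gives (a) and the bound on $H$.
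\item By \eqref{potential}, $B\le\mu:=\mu_0+C/L$. By \eqref{barrier},
\[
(\Delta+\mu)\varphi\le-\big(\tfrac14-C'/L\big)w\le-\tfrac18w .
\]
\end{itemize}
The functions $\varphi$ and $w$ are comparable, and $|\nabla\log\varphi|$ is bounded. Lemma \ref{maxprinciple} and Schauder estimates now give (b). By uniqueness, $J^{-1}$ preserves invariant sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
The constant $\delta$ of Theorem \ref{analytic} does not depend on $L$, so we may fix $L$ with $\|H\|_{1,w}\le\delta$. For every large $k$ we obtain a $G$-equivariant solution $(g,\Phi)$ of \eqref{HE} with $\lambda=2k$. Proposition \ref{reduction} gives a complete Einstein metric of bounded curvature on
\[
(G/K\times\RR)\times\RR\times\RR^m,\qquad m=kd,
\]
which is invariant under $\widehat G=(G\times\RR)\ltimes\RR^m$. As a $\widehat G$-manifold this is $\widehat G/K\times\RR$, the orbits being the level sets of $\rho$.

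It remains to study the ends. As $\rho_0\to\pm\infty$, both $\eta$ and $\sigma_0$ tend to zero. So \eqref{chart} converges on compact sets to a totally geodesic embedding of $\HH^n$. Since $\|\nu\|_{3,w}<\infty$ and $w\to0$, the map $b^{-1}\Phi$ has the same limit in $C^3_{\rm loc}$. Along a subsequence, $v$ converges in $C^2_{\rm loc}$ to a solution of $v=T_2(0,v)$ on $\HH^n$ with $\sn{v}_2\le R$.

The second estimate in \eqref{lipschitz} uses only hypothesis (a), and it holds without any invariance assumption. It shows that this solution is unique. Hence it is invariant under the isometries of $\HH^n$, and the limit of $g$ is a multiple of the hyperbolic metric. By Proposition \ref{reduction}, the limit of \eqref{metric} is an Einstein metric on which $(AN\times\RR)\ltimes\RR^m$ acts simply transitively, where $AN$ is an Iwasawa subgroup of $\SO_0(n,1)$. It is thus an Einstein solvmanifold. By elliptic regularity in harmonic coordinates, pointed $C^2$ convergence of Einstein metrics implies smooth pointed convergence.
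\end{proof}

\section{Disconnected cocompact group}\label{disconnected}

If $X$ is flat, the coupling constant can be changed by rescaling the map, with no need to repeat the fibre. This is what keeps the dimension fixed in Theorem \ref{mainC}. We identify $X=\RR^6=\CC^3$ with the diagonal matrices in $P_7$. Translations of $X$ are then induced by diagonal elements of $\SL_7(\RR)$.

\subsection{The minimal submanifold}

Let $\mathcal A=\CC^3/\Gamma_0$ be the Jacobian of a non-hyperelliptic curve of genus three. Its theta divisor $\Theta$ is smooth and ample, and after a translation $\Theta=-\Theta$. Let $\Sigma^4\subset\CC^3$ be the preimage of $\Theta$, and let $\Gamma=\Gamma_0\rtimes\{\pm1\}$.

\begin{lemma}\label{theta}
The manifold $\Sigma$ is connected, simply connected and not contractible. It is minimal, and it satisfies hypotheses (a) and (b) of Theorem \ref{analytic} for $w=1$ and the group $\Gamma$.
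\end{lemma}

\begin{proof}
By the Lefschetz hyperplane theorem, $\Theta$ is connected and $\pi_1(\Theta)\to\pi_1(\mathcal A)=\ZZ^6$ is an isomorphism. So $\Sigma$ is the universal cover of $\Theta$. It is not contractible, because $\ZZ^6$ has cohomological dimension $6>\dim_\RR\Theta$. It is minimal because it is a complex submanifold, and (a) holds because $\Theta$ is compact.

On a compact complex submanifold of a K\"ahler manifold, the Jacobi fields are the holomorphic sections of the normal bundle $N$ \cite[\S3.5]{Sim}. Consider the exact sequence $0\to\mathcal O\to\mathcal O(\Theta)\to N\to0$ on $\mathcal A$. Since $h^0(\mathcal O(\Theta))=1$, $h^1(\mathcal O(\Theta))=0$ and $h^1(\mathcal O)=3$, we get $h^0(N)=3$. An ample divisor is not invariant under a one-parameter group of translations. So the normal parts of the constant vector fields form a space of complex dimension three, and they are all the Jacobi fields. They change sign under $-1$, so none of them is invariant except zero. As $J$ is self-adjoint and elliptic on $\Theta$, (b) follows.
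\end{proof}

\subsection{Proof of Theorem \ref{mainC}}

Let $\lambda_j\to\infty$, and let $(g_j',\Phi_j')$ be the solutions given by Theorem \ref{analytic}. Put $c_j=\sqrt{\lambda_j/2}$. The Ricci tensor is scale invariant, so $(c_j^2g_j',c_j\Phi_j')$ solves \eqref{HE} with $\lambda=2$. Proposition \ref{reduction}, with $k=1$ and $d=7$, gives a complete metric $g_j$ with $\Ric(g_j)=-7g_j$ on
\[
M_j=\Sigma\times\RR\times\RR^7 .
\]
The group $(\Gamma_0\times\RR)\ltimes\RR^7$ acts isometrically, with orbit space $\Theta$. By Lemma \ref{theta}, $M_j$ is simply connected and not contractible.

Let $p_j\in M_j$. After applying isometries we may assume that $p_j=(x_j,0,0)$. Use $g_0$-normal coordinates at $x_j$, dilated by $c_j$. By \eqref{bounds}, the metrics $c_j^2g_j'$ converge in $C^2_{\rm loc}$ to the flat metric of $\RR^4$. Along a subsequence, the maps $c_j(\Phi_j'-\Phi_j'(x_j))$ converge in $C^2_{\rm loc}$ to a linear isometric embedding $\RR^4\to\RR^6$. Subtracting the constant $c_j\Phi'_j(x_j)$ amounts to a diagonal change of the coordinates $z$. Hence $(M_j,g_j,p_j)$ converges in $C^2$, and therefore smoothly, to an Einstein metric
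\[
\tfrac27|dx|^2+dt^2+\sum_{i=1}^7e^{2t+\ell_i(x)}dz_i^2
\]
on $\RR^{12}$, where the $\ell_i$ are linear forms. This is a left-invariant metric on a solvable group $\RR^5\ltimes\RR^7$.

Finally, suppose that $M_j$ is the Riemannian product of a homogeneous manifold and a compact manifold $Y$. Since $\Sigma$ is a Stein surface, $M_j$ has no homology above degree two, so $\dim Y\le2$. Now $Y$ is closed and simply connected, and its Ricci tensor is $-7$ times its metric. So $Y$ is a point. Then $M_j$ is homogeneous, hence contractible by \cite{BL}, which is a contradiction. \qed

\end{document}
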